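\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}[lem]{Proposition}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Ca}{\mathrm{Ca}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\de}{\partial}
\newenvironment{pf}[1][Proof]{\medskip\noindent\textbf{#1.} }{\hfill Q.E.D.\medskip}

\begin{document}

\title{THE CALABI FLOW WITH SMALL SCALE-INVARIANT ENERGY}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Abstract.} In complex dimension $n$, we prove that the Calabi flow in the class of a constant scalar curvature metric exists for all time and converges, provided only that the initial scalar curvature is close to its average in $L^n$. When $c_1(M)=0$, small Calabi energy and a one-sided Ricci bound also suffice. The exponent $n$ is optimal: for $p<n$, smallness in $L^p$ gives no curvature bound at positive times if $n\ge3$, and it does not prevent finite time singularities if $n=10$.

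\section{Introduction}

By Yau's theorem \cite{Y}, each K\"ahler class on a compact manifold with vanishing first Chern class contains a Ricci-flat metric. In other classes one looks for a K\"ahler metric of constant scalar curvature (a cscK metric), and Calabi \cite{Ca} proposed to find it by a parabolic equation. Let $(M,\omega)$ be a compact connected K\"ahler manifold of complex dimension $n\ge2$. Write $dd^c=\frac{\sqrt{-1}}2\de\bar\de$ and $\omega_\vp=\omega+dd^c\vp$. The Calabi flow is
$$\frac{\de\vp}{\de t}=R(\omega_\vp)-\mu,$$
where $R=\tr_{\omega_\vp}\Ric(\omega_\vp)$ and $\mu$ is the average of $R$. For $p\ge1$ put
$$E_p(\omega_\vp)=\int_M|R(\omega_\vp)-\mu|^p\,\omega_\vp^n .$$
The flow decreases the Calabi energy $\Ca=E_2$. Multiplying a metric by $\lambda$ multiplies $E_p$ by $\lambda^{n-p}$. Thus $E_n$ is scale-invariant, while the Calabi energy is supercritical for $n\geq3$.

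Chen and He \cite{CH} proved that the flow converges if it starts $C^{3+\alpha}$-close to a cscK metric, and He and Zeng \cite{HZ} treated initial metrics that are close in $L^\infty$. Tosatti and Weinkove \cite{TW} showed that if $c_1(M)=0$ and
\begin{equation}\label{tw}
-K\omega\le\Ric(\omega_0)\le K\omega,
\end{equation}
then the flow from $\omega_0\in[\omega]$ converges as soon as $\Ca(\omega_0)$ is small. They proved a similar theorem near the canonical class when $c_1(M)<0$. Li and Zheng \cite{LZ} gave further small energy theorems under geometric bounds. Extending the estimates of Chen and Cheng \cite{CC}, Li, Zhang and Zheng \cite{LZZ} showed that the flow continues as long as $E_p$ stays bounded for some $p>n$. For $n=2$, Li and Wang \cite{LW} recently proved long time existence in a cscK class assuming only that the Calabi energy is small. On the other hand, a finite time singularity on $\mathbb{CP}^{10}$ has been constructed in \cite{OAI}.

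Our main result is a small energy theorem in every dimension with no auxiliary bound on the initial metric.

\begin{thm}\label{main1}
Let $\omega$ be a cscK metric on $M$. There exist $\ve,C>0$ depending only on $(M,\omega)$ such that if $\omega_0$ is a K\"ahler metric in $[\omega]$ with
$$\int_M|R(\omega_0)-\mu|^n\,\omega_0^n<\ve,$$
then the Calabi flow $\omega_t$ starting at $\omega_0$ exists for all time, satisfies $|\Rm(\omega_t)|\le C(1+t^{-1/2})$, and converges exponentially fast in $C^\infty$ to a cscK metric in $[\omega]$.
\end{thm}

Holomorphic vector fields are allowed. By H\"older's inequality, the hypothesis holds if $E_p(\omega_0)$ is bounded for some $p>n$ and $\Ca(\omega_0)$ is small. Since \eqref{tw} bounds the scalar curvature \cite[Lemma 1]{TW}, Theorem \ref{main1} contains \cite[Theorem 1]{TW}. For $n=2$ the long time existence is that of \cite{LW}.

The same method shows that either half of \eqref{tw} is enough. Here we assume no bound on $E_n$.

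\begin{thm}\label{main2}
Suppose that $c_1(M)=0$, and fix a K\"ahler metric $\omega$ and a constant $K>0$. There exists $\ve>0$ depending only on $(M,\omega)$ and $K$ such that if a K\"ahler metric $\omega_0\in[\omega]$ satisfies
\begin{enumerate}
\item[(i)] either $\Ric(\omega_0)\ge-K(\omega+\omega_0)$ or $\Ric(\omega_0)\le K(\omega+\omega_0)$,
\item[(ii)] $\Ca(\omega_0)<\ve$,
\end{enumerate}
then the Calabi flow starting at $\omega_0$ exists for all time and converges exponentially fast in $C^\infty$ to the Ricci-flat metric in $[\omega]$.
\end{thm}

One would like to drop (i) altogether, or to lower the exponent in Theorem \ref{main1}. Neither is possible in general.

\begin{thm}\label{main3}
Let $\omega$ be a cscK metric on $M$, and let $1\le p<n$ and $\ve>0$.
\begin{enumerate}
\item[(a)] If $n\ge3$, then for any $T,\Lambda>0$ there is $\omega_0\in[\omega]$ with $E_p(\omega_0)<\ve$ whose flow has $\sup_M|R(\omega_t)|\ge\Lambda$ at every time $t\le T$ at which it exists.
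\item[(b)] If $n=10$, there is $\omega_0\in[\omega]$ with $E_p(\omega_0)<\ve$ whose flow becomes singular in finite time.
\end{enumerate}
\end{thm}

So for $n\geq3$, Theorem \ref{main1} holds with $E_p$ in place of $E_n$ exactly when $p\ge n$. Taking products in (b), we see that \cite[Theorem 1]{TW} is false without \eqref{tw} on a torus of each dimension $n\ge10$. Part (b) uses the self-similar solution of \cite{OAI}, whose construction is computer-assisted. Nothing else here depends on it. We do not decide whether singularities with small Calabi energy occur for $3\le n\le9$. Also, our constants depend on the K\"ahler class, so we do not recover the uniformity over nearby classes in \cite[Theorem 2]{TW}.

Smallness of $E_n$ does not bound $\omega_0$ in terms of $\omega$, and $E_n$ is not known to decrease along the flow, so the argument of \cite{TW} does not apply. Instead we prove in section 2 that every blow-up of the initial metrics is Euclidean at the level of potentials. In section 3 we show that this is enough to start the flow, and we deduce Theorems \ref{main1} and \ref{main2}. Theorem \ref{main3} is proved in section 4. The letters $C$ and $c$ denote positive constants, uniform along the sequences considered.

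\section{Compactness results}

Write $V=\int_M\omega^n$, $F=\log(\omega_\vp^n/\omega^n)$ and $\Ent(\omega_\vp)=\frac1V\int_MF\,\omega_\vp^n$. The ball of radius $r$ about $0\in\C^n$ is $B_r$, and psh means plurisubharmonic. We use the following standard facts.

\begin{enumerate}
\item[(A)] Let $h$ be smooth on a closed ball of radius at most $1$ and nonpositive on its boundary. Let $\Gamma$ be the set where $h>0$ and the real Hessian of $h$ is nonpositive. Then $(\sup h)_+^{2n}\le C_n\int_\Gamma\det(-h_{k\bar l})^2$. This is the complex form of the Alexandrov maximum principle, see \cite{Bl}.
\item[(B)] There is $\alpha>0$ with $\int_Me^{-\alpha\rho}\omega^n\le C$ for all $\omega$-psh $\rho$ with $\sup\rho=0$ \cite{Ti}. If psh functions $v_j$ converge in $L^1_{loc}$ to a bounded function $v$, then $Dv_j\to Dv$ \cite{Ho} and $e^{-pv_j}\to e^{-pv}$ \cite{DK} in $L^1_{loc}$, for every $p>0$.
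\item[(C)] Potentials with $\sup\vp=0$ and $\|e^F\|_{L^2}\le C$ are uniformly bounded and equicontinuous \cite{Ko}.
\item[(D)] Let $\M$ be the Mabuchi energy, with $\M(\omega)=0$ and variation $-\frac1V\int_M\dot\vp\,(R-\mu)\,\omega_\vp^n$. For K\"ahler potentials $\vp,\vp'$ we have \cite[Theorem 1.1, Lemma 3.5]{BB}
$$\M(\omega_\vp)-\M(\omega_{\vp'})\le\frac1V\int_M(R(\omega_\vp)-\mu)\,\dot\gamma\;\omega_\vp^n,$$
where $\dot\gamma$ is the initial velocity of the weak geodesic from $\vp$ to $\vp'$. It satisfies $|\dot\gamma|\le\sup|\vp'-\vp|$, and $0\le\dot\gamma\le\vp'-\vp$ if $\vp\le\vp'$.
\end{enumerate}

We call a sequence of K\"ahler metrics $\omega_j=\omega+dd^c\vp_j$, with $\sup\vp_j=0$, \emph{tame} if there are a constant $A$ and smooth $A\omega$-psh functions $\psi_j$, converging in $L^1$ to a bounded function, such that
\begin{equation}\label{tame}
\Ent(\omega_j)\le A,\qquad|R(\omega_j)|\le A+\tr_{\omega_j}(A\omega+dd^c\psi_j).
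\end{equation}
This notion does not depend on the choice of $\omega$ in its class. The first lemma adapts the $C^0$ estimate of Chen and Cheng \cite{CC}.

\begin{lem}\label{global}
A tame sequence satisfies $|F_j|+\psi_j\le C$, and a subsequence of $\vp_j$ converges uniformly.
\end{lem}

\begin{pf}
We drop the index $j$ and assume $\psi\le0$. By (B), $e^{-\psi}$ is bounded in every $L^p$. Since $\Delta_\vp F=-R(\omega_\vp)+\tr_{\omega_\vp}\Ric(\omega)$, for a large constant $\lambda$ we have
\begin{equation}\label{lapF}
\Delta_\vp(\pm F+\psi-\lambda\vp)\ge2\,\tr_{\omega_\vp}\omega-C.
\end{equation}
By Yau's theorem, solve $\omega_\rho^n=b^{-1}(1+F^2)^{1/2}\omega_\vp^n$ with $\sup\rho=0$. The entropy bound gives $1\le b\le C$. Put $\kappa=\min(1,\alpha/8)$ and $H=F+\psi+\kappa\rho-\lambda\vp$. By the arithmetic-geometric mean inequality,
$$\Delta_\vp H\ge c(1+F^2)^{1/2n}+\tr_{\omega_\vp}\omega-C.$$
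Take a coordinate ball $B_1$ of uniform size centered at a maximum point $x_0$ of $H$, and $c_0>0$ with $c_0\,dd^c|z|^2\le\omega$. Apply (A) to $h=H-H(x_0)+c_0(1-|z|^2)$. On $\Gamma$ we have $-C\le\Delta_\vp h\le0$ and $|F|\le C$, so $\det(-h_{k\bar l})\le C$. Hence $|\Gamma|\ge c$. Also $H(x_0)\le H+c_0\le C-\lambda\vp$ on $\Gamma$. As $\vp$ is bounded in $L^1$, this gives $H\le C$.

Thus $F\le C-\psi-\kappa\rho$, and $e^F$ is bounded in $L^4$. By (C), $\vp$ and $\rho$ are bounded and equicontinuous, so $F+\psi\le C$. Finally, at a maximum of $-F+\psi-\lambda\vp$, \eqref{lapF} bounds $\tr_{\omega_\vp}\omega$ and hence $-F$. Therefore $-F+\psi\le C$.
\end{pf}

We turn to small scales. By a \emph{pair} we mean smooth psh functions $u,v$ on $\overline{B_1}$ such that $dd^cu>0$ and $f=\log\det(u_{k\bar l})$ satisfies $|\Delta_uf|\le\Delta_uv$. Here $\Delta_u$ is the Laplacian of $dd^cu$. The function $f$ need not be uniformly bounded, and we measure its oscillation relative to $v$ by
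$$O(E)=\sup_E(v+f)+\sup_E(v-f)-2\sup_Ev,\qquad E\subset B_1.$$
Pairs and the quantity $O$ are preserved by affine changes of coordinates, by multiplying $u$ by a positive constant, and by adding a pluriharmonic function to $u$. The next lemma follows the perturbation scheme of Caffarelli \cite{Caf} (see \cite{CX} for the complex case). Part (a) uses Moser's logarithmic estimate, and is related to the Harnack inequality of \cite{CG}.

\begin{lem}\label{step}
There are $\delta_0,\theta\in(0,\frac1{16}]$ depending only on $n$ with the following property. Let $0<\delta\le\delta_0$ and $0<\lambda\le\Lambda$, and let $(u_j,v_j)$ be pairs with
$$\big|u_j-|z|^2\big|\le\delta,\qquad O_j(B_1)\le\lambda,\qquad v_j-\sup_{B_1}v_j\to0\ \text{ in }L^1_{loc}(B_1).$$
\begin{enumerate}
\item[(a)] There is $c=c(n,\Lambda)>0$ such that, for large $j$, $O_j(E)\le(1-c)\lambda$ whenever $B_{\theta/2}\subset E\subset B_{1/8}$.
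\item[(b)] There is $\sigma=\sigma(n,\delta)>0$ such that if $\lambda\le\sigma$, then for large $j$ there are a complex linear map $T_j$ with $\|T_j^{\pm1}\|\le2$ and a pluriharmonic $p_j$ with $|\theta^{-2}u_j(\theta T_jz)-p_j-|z|^2|\le\delta$ on $B_1$.
\end{enumerate}
\end{lem}

\begin{pf}
We drop the index, take $j$ large, and normalize $\sup_{B_1}v=0$. Constants depend on $n$ and $\Lambda$. Since $O(B_1)\le\lambda$, there is a constant $a$ such that both functions
$$w_\pm=\tfrac2\lambda\big(v\pm(f-a)\big)$$
are at most $1$. They satisfy $\Delta_uw_\pm\ge0$, and
\begin{equation}\label{fa}
|f-a|\le\lambda/2-v.
\end{equation}
The Chern-Levine-Nirenberg inequality bounds $\int_{B_{1/2}}e^f$ from above. Applying (A) to $\frac18-u$ bounds $\int_{B_{1/2}}e^{2f}$ from below. By \eqref{fa} and (B), it follows that $|a|\le C$ and $\int_{B_{3/4}}e^{4f}\le C$.

(a) As $w_++w_-\le0$, one of the two functions, call it $w$, is nonpositive on at least half of $B_{1/2}$. For a small fixed $\kappa>0$ put $q=-\log(1+\kappa-w)$. Then $q\le\log\frac1\kappa$ and $\Delta_uq\ge|\de q|_u^2$. Let $\zeta$ be a cutoff function supported in $B_{3/4}$ and equal to $1$ on $B_{1/2}$. Integrating by parts and using Chern-Levine-Nirenberg again,
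$$\int\zeta^2|\de q|_u^2\,e^f\le4\int|\de\zeta|_u^2\,e^f\le C\int_{B_{3/4}}dd^c|z|^2\wedge(dd^cu)^{n-1}\le C.$$
We have $e^{2v}\le Ce^f$ and $|Dq|^2\le C|\de q|^2_u\sum u_{k\bar k}$. The integral of $\sum u_{k\bar k}$ over $B_{1/2}$ is bounded, so Cauchy-Schwarz gives $\int_{B_{1/2}}e^v|Dq|\le C$. By (B), $v$ and $Dv$ tend to $0$ in $L^1(B_{1/2})$. The Poincar\'e inequality for $e^vq_+$, which vanishes on half of the ball, now gives
$$\int_{B_{1/2}}q_+\le C+o(1),$$
with $C$ independent of $\kappa$. Hence $S=\{w>1-\kappa\}\cap B_{1/2}$ has $|S|\le C/\log\frac1{2\kappa}$.

Apply (A) on $B_{1/2}$ to $h=\kappa^{-1}(w-1+\kappa)-4(u+\delta)$. Then $\Gamma\subset S$ and $\Delta_uh\ge-4n$, so $\det(-h_{k\bar l})\le4^ne^f$ on $\Gamma$. Thus $\sup h\le C|S|^{1/4n}\le\frac14$ if $\kappa=\kappa(n,\Lambda)$ is small. On $B_{1/8}$ we have $4(u+\delta)\le\frac14$, so $w\le1-\kappa/2$ there. Therefore
$$O(E)\le\tfrac\lambda2\big(2-\tfrac\kappa2\big)-2\sup_{B_{\theta/2}}v=\big(1-\tfrac\kappa4\big)\lambda+o(1).$$

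(b) We may take $\Lambda=1$. By \eqref{fa} and (B), $\|e^f-e^a\|_{L^2(B_{3/4})}\le C\sigma+o(1)$. Let $\tilde u$ be the smooth psh solution of $\det(\tilde u_{k\bar l})=e^a$ on $B_{3/4}$ with $\tilde u=u$ on the boundary \cite{CKNS}. Apply (A) to $h=\pm(u-\tilde u)$. On $\Gamma$ we have $\det(-h_{k\bar l})\le|e^f-e^a|$, so
$$|u-\tilde u|\le C\sigma^{1/n}+o(1).$$
For small $\sigma$ this gives $|\tilde u-|z|^2|\le2\delta$. Then $\tilde u-(1+16\delta)|z|^2$ has an interior maximum and $\tilde u-(1-16\delta)|z|^2$ has an interior minimum, so $|a|\le C\delta$.

The function $\phi=e^{-a/n}\tilde u-|z|^2$ satisfies $\det(I+\phi_{k\bar l})=1$ and $|\phi|\le C\delta$. Extended by zero off the positive matrices, the determinant is degenerate elliptic, and it is smooth and uniformly elliptic near $I$. Savin's theorem \cite{Sa} says that a solution of such an equation with small supremum has small $C^{2+\beta}$ norm on a smaller ball. If $\delta_0$ is small, this and the Schauder estimates give $\|\tilde u-|z|^2\|_{C^3(B_{1/4})}\le C\delta$. Choose $T$ transforming the complex Hessian of $\tilde u$ at $0$ into the identity. By Taylor's formula, $\theta^{-2}u(\theta Tz)-|z|^2$ differs on $B_1$ from a pluriharmonic polynomial by at most
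$$C\theta\delta+\theta^{-2}\big(C\sigma^{1/n}+o(1)\big).$$
This is less than $\delta$ if we choose first $\theta$ and then $\sigma$ small.
\end{pf}

\begin{lem}\label{blowup}
Let $\omega_j$ be tame, with $\vp_j\to0$ uniformly. Let $x_j\in M$ and $r_j\to0$. After passing to a subsequence, there are holomorphic embeddings $\Phi_j:B_{L_j}\to M$, with $\Phi_j(0)=x_j$ and $L_j\to\infty$, such that
$$r_j^{-2}\Phi_j^*\omega_j=dd^cU_j,\qquad U_j\to|z|^2\ \text{ locally uniformly on }\C^n.$$
\end{lem}

\begin{pf}
We may assume $x_j\to x$. Work in a chart about $x$ in which $\omega=dd^ch$ and $(h_{k\bar l}(x))=I$. Put $u_j=h+\vp_j$ and $v_j=\psi_j+Ah+\frac Anu_j$. Then $v_j$ is psh and converges in $L^1$ to a bounded function $v$. By \eqref{tame} and Lemma \ref{global}, $|\Delta_{u_j}f_j|\le\Delta_{u_j}v_j$ and $|f_j|+v_j\le C$.

We first show that $v_j$ disappears at small scales. Suppose that $s_j\to0$ and that $S_j$ are complex linear maps with $B_{s_j^{5/4}}\subset S_j(B_1)\subset B_{s_j^{3/4}}$. We claim that $\tilde v_j(z)=v_j(x_j+S_jz)$ satisfies
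\begin{equation}\label{vanish}
\tilde v_j-\sup_{B_1}\tilde v_j\to0\quad\text{in }L^1_{loc}(B_1).
\end{equation}
The supremum of $v_j$ on $B_s(x_j)$ is a convex function of $\log s$. For each fixed $s$ and large $j$ it lies in $[-C,C]$, with $C$ independent of $s$. Comparing slopes, we find that the supremum on $B_{s_j^{5/4}}(x_j)$ is at least $-o(\ell_j)$, where $\ell_j=\frac12\log(1/s_j)$. Now $m_j(t)=\sup_{B_{e^t}}\tilde v_j$ is convex for $t\le\ell_j$, with $m_j(\ell_j)\le C$ and $m_j(0)\ge-o(\ell_j)$. So
$$0\le m_j(0)-m_j(-1)\le\frac{m_j(\ell_j)-m_j(0)}{\ell_j}\to0.$$
Compactness of psh functions, Hartogs' lemma and the maximum principle give \eqref{vanish}.

Fix $\delta\le\delta_0$ and let $\sigma=\sigma(n,\delta)$. Choose $\tau_j\to0$ so slowly that $r_j=o(\tau_j)$, $\sup|\vp_j|=o(\tau_j^2)$ and $\|v_j-v\|_{L^1}\le\tau_j^{2n}$. The last condition bounds $\sup_{B_{\tau_j}(x_j)}v_j$ from below, so $O_j(B_{\tau_j}(x_j))\le C$. For each fixed $k$, the rescalings of $u_j$ about $x_j$ at scale $8^{-k}\tau_j$ converge uniformly to $|z|^2$ modulo pluriharmonic functions. By \eqref{vanish} we may apply Lemma \ref{step}(a) any fixed number of times. After replacing $\tau_j$ by $8^{-k}\tau_j$ for a suitable $k$, we thus have $O_j(B_{\tau_j}(x_j))\le\sigma$ for large $j$.

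Call $(j,k)$ \emph{good} if, with $s=\theta^k\tau_j$, there is a map $\Phi(z)=x_j+sTz$ with $\|T^{\pm1}\|\le2^k$ such that $O_j(\Phi(B_1))\le\sigma$ and $s^{-2}\Phi^*\omega_j$ has a potential within $\delta$ of $|z|^2$ on $B_1$. We have seen that $(j,0)$ is good for large $j$. Suppose that along a subsequence $(j,k_j)$ is good and $(j,k_j+1)$ is not. Since $2^k\le\theta^{-k/4}\le s^{-1/4}$, \eqref{vanish} applies to the corresponding maps. Parts (a) and (b) of Lemma \ref{step} then show that $(j,k_j+1)$ is good for large $j$, a contradiction. So for large $j$, $(j,k)$ is good for every $k\ge0$.

Given $L$, choose $k$ with $Lr_j\le\theta^k\tau_j\le Lr_j/\theta$. Rescaling gives an embedding of $B_L$ on which $r_j^{-2}\omega_j$ has a potential within $\delta L^2/\theta^2$ of $|z|^2$. Since $\delta$ and $L$ are arbitrary, a diagonal argument finishes the proof.
\end{pf}

The last lemma of this section is needed only for Theorem \ref{main2}.

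\begin{lem}\label{cy}
Let $\omega$ be Ricci-flat, and let $\omega_j=\omega+dd^c\vp_j$ satisfy $\sup\vp_j=0$ and $\Ca(\omega_j)\to0$. Then $e^{F_j}\to1$ and $\vp_j\to0$ in $L^1(\omega^n)$.
\end{lem}

\begin{pf}
Drop the index, and put $\nu=\omega_\vp^n/V$ and $\ve=\int|R|\,d\nu\to0$. Here $R=-\Delta_\vp F$ and $\M=\Ent$. The main point is that $e^F$ is uniformly integrable.

Let $\vartheta(x)=2/(1+e^{-x})$. Since $\vartheta$ is increasing and $\vartheta(0)=1$, by \cite[Theorem 4]{Y} we can solve
$$\omega_\rho^n=\vartheta(w)\,\omega_\vp^n,\qquad w=F+\tfrac\alpha2(\rho-\vp).$$
Then $\Delta_\vp w\ge-R+\frac{n\alpha}2(\vartheta(w)^{1/n}-1)$. Integrating over $\{w>0\}$ gives $\int(\vartheta(w)-1)_+d\nu\le C\ve$. As $\int\vartheta(w)\,d\nu=1$, it follows that $\nu(|w|>1)\le C\ve$. Put $s=-\frac\alpha2\sup\rho$. By (B), for $L>0$ the inequalities $-\alpha\vp\le F+L$ and $-\alpha(\rho-\sup\rho)\le F+L$ fail on a set of $\nu$-measure at most $Ce^{-L}$. So outside a set of $\nu$-measure $C(e^{-L}+\ve)$ we have $|F-s|\le1+\frac12(F+L)$, and hence
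\begin{equation}\label{good}
\tfrac23(s-1)-\tfrac13L\le F\le2s+L+2,\qquad-\alpha\vp\le2s+2L+2.
\end{equation}

To bound $s$ we compare $\vp$ with a smoothed envelope, as in \cite{Be}. For $N\ge1$ and large $\beta$, solve the Aubin-Yau equation
$$\omega_{\vp'}^n=e^{\beta(\vp'-\vp-N)}\omega_\vp^n+e^{\beta\vp'}\omega^n.$$
The maximum principle gives $\vp'\le0$ and $\vp'-\vp\le N$. At a minimum of $\vp'-\vp$ it gives $1\le e^{\beta(\vp'-\vp)}(1+e^{-F})$. Choose $\beta$, depending on $\vp$, so large that $\vp'-\vp\ge-1$ and $F\le\beta$. Then $\omega_{\vp'}^n/\omega^n$ is at most $2$ on $\{\vp\ge1-N\}$, and at most $e^F+1$ everywhere. So
$$\Ent(\omega_{\vp'})\le\int_{\{\vp<1-N\}}F_+\,d\nu+C.$$
By (D), $\Ent(\omega_\vp)\le\Ent(\omega_{\vp'})+N\ve$. As $\Ent(\omega_\vp)\ge\int F_+\,d\nu-1$, we obtain
$$\int_{\{\vp\ge1-N\}}F_+\,d\nu\le C+N\ve.$$
Fix $L$ so that \eqref{good} holds on a set of $\nu$-measure $\frac12$. If $s\ge0$, the choice $N=1+(2s+2L+2)/\alpha$ gives $s\le C+C\ve s$. Thus $s\le C$. Now \eqref{good} for arbitrary $L$ shows that $e^F$ is uniformly integrable.

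Let $H$ be a primitive of $\vartheta'(x)^2e^{-x}$. It is bounded, so
$$\int_M|\de\vartheta(F)|^2_{\omega_\vp}\,\omega^n=\int_MH(F)R\,\omega_\vp^n\le C\ve.$$
Since $\int_M\tr_\omega\omega_\vp\,\omega^n=nV$, Cauchy-Schwarz shows that $d\vartheta(F)\to0$ in $L^1(\omega^n)$. By the Poincar\'e inequality, along subsequences $F$ converges almost everywhere to a constant in $[-\infty,\infty]$. Uniform integrability and $\int e^F\omega^n=V$ force this constant to be $0$, and give $e^F\to1$ in $L^1$. Finally $\Delta_\omega\vp\ge n(e^{F/n}-1)$. So every $L^1$ limit of $\vp_j$ is subharmonic on $M$, and hence zero.
\end{pf}

\section{The Calabi flow}

We use two results of Chen and He \cite{CH}. The flow continues as long as its Ricci curvature is bounded. If the initial potential relative to a cscK metric is small in $C^{3+\alpha}$, then the flow exists for all time and converges exponentially fast in $C^\infty$ to a cscK metric. We begin with a local estimate.

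\begin{lem}\label{local}
There is $\eta_0=\eta_0(n)>0$ with the following property. Let $U=|z|^2+\phi$ be a smooth solution of $\de_tU=R(dd^cU)$ on $B_1\times[\frac12,1]$, with $dd^cU>0$, $|\phi|\le\eta_0$ and $|\Rm(dd^cU)|\le\eta_0$. Then on $B_{1/8}\times[\frac34,1]$ we have $\frac12I\le(U_{k\bar l})\le2I$, all derivatives of $\phi$ are bounded by constants depending only on $n$ and their order, and
$$|D^k\phi|\le C\sup_{B_1\times[1/2,1]}|\phi|\qquad(k\le4).$$
\end{lem}

\begin{pf}
Fix a time, and write $g=(U_{k\bar l})$ and $\eta=\eta_0$. For a constant unit vector $\xi$, the curvature bound shows that $\log g(\xi,\bar\xi)+C\eta U$ is psh. So $g(\xi,\bar\xi)e^{C\eta U}$ is subharmonic. Averages of $g$ against a smooth radial kernel of radius $\frac14$ equal $I+O(\eta)$, by integration by parts. The mean value inequality therefore gives $g\le(1+C\eta)I$ on $B_{3/4}$. The average of $\tr\,g$ about $0$ then shows that $|g-I|\le C\eta$ at some point of $B_{1/4}$.

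The function $f=\log\det g$ satisfies $f\le C\eta$ and $|f_{k\bar l}|\le C\eta$ on $B_{3/4}$. By Harnack's inequality, $|f|\le C\eta$ on $B_{5/8}$. Hence $|g-I|\le C\eta$ there, and $f$ is bounded in $C^{1+1/2}(B_{1/2})$. The $C^{2+\beta}$ estimate for the Monge-Amp\`ere equation \cite{TWWY} and the Schauder estimates bound $\phi$ in $C^{3+1/2}(B_{1/4})$.

As $|\de_t\phi|\le C$, interpolation shows that $D^2\phi$ and $D^3\phi$ are also uniformly H\"older continuous in time. The equation has the form
\begin{equation}\label{eqphi}
\de_t\phi+g^{k\bar l}g^{p\bar q}\phi_{k\bar lp\bar q}=g^{-1}*g^{-1}*g^{-1}*D^3\phi*D^3\phi.
\end{equation}
We regard it as a homogeneous linear parabolic equation for $\phi$ with H\"older coefficients. The interior Schauder estimates and bootstrapping prove the lemma.
\end{pf}

\begin{prop}\label{flow}
Let $\omega$ be cscK. Let $\omega_j$ be tame, with $\vp_j\to0$ uniformly and $\Ca(\omega_j)\to0$. There is $t_0>0$ such that, for large $j$, the flow $\omega_j(t)$ starting at $\omega_j$ satisfies $|\Rm|\le t^{-1/2}$ on $(0,t_0]$, exists for all time, and converges exponentially fast to a cscK metric.
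\end{prop}

\begin{pf}
Fix a small $\eta=\eta(n)\le1$. We claim that there is $t_0>0$ such that, for large $j$, the flow exists on $[0,t_0]$ and satisfies
\begin{equation}\label{curv}
|\Rm(\omega_j(t))|\le\eta\,t^{-1/2}.
\end{equation}
If not, then along a subsequence equality holds in \eqref{curv} for the first time at some $(x_j,t_j)$ with $t_j\to0$. Apply Lemma \ref{blowup} with $r_j=t_j^{1/4}$, and put
$$U_j(\cdot,t)=U_j+r_j^{-2}\int_0^{t_jt}R(\omega_j(s))\circ\Phi_j\,ds,\qquad0\le t\le1.$$
These are potentials for $r_j^{-2}\Phi_j^*\omega_j(t_jt)$. They solve $\de_tU=R(dd^cU)$, satisfy \eqref{curv}, and have $|U_j(\cdot,t)-U_j|\le C\eta t^{1/2}$. On any compact subset of $\C^n\times(0,1]$, for large $j$, we can apply Lemma \ref{local} about each point $(z,t)$ at scale $t^{1/4}$. So a subsequence converges smoothly to a solution $|z|^2+\phi$ on $\C^n\times(0,1]$. The limit satisfies \eqref{curv}, with equality at $(0,1)$, and
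$$m:=\sup\,t^{-1/2}|\phi|\le C\eta.$$

We show that $\phi=0$, by an argument of the kind used in \cite{KL,HZ}. Lemma \ref{local} gives $|D^k\phi|\le Cm\,t^{(2-k)/4}$ for $k\le4$. By \eqref{eqphi}, with $\Delta$ the Euclidean Laplacian,
$$|\de_t\phi+\Delta^2\phi|\le Cm^2t^{-1/2}.$$
The kernel of $e^{-t\Delta^2}$ has $L^1$ norm independent of $t$. Duhamel's formula from time $s$ gives $|\phi(t)|\le Cms^{1/2}+Cm^2t^{1/2}$. Letting $s\to0$ we get $m\le Cm^2$, so $m=0$ if $\eta$ is small. This contradicts the equality at $(0,1)$, and proves the claim.

By \eqref{curv}, $|\vp_j(t)|\le\sup|\vp_j|+C\eta t^{1/2}+|\mu|t$. About each point there are uniform coordinates in which $\omega$ has potential $|z|^2+O(|z|^3)$. After decreasing $t_0$, we can thus apply Lemma \ref{local} at scale $t^{1/4}$, for $t$ in any compact subset of $(0,t_0]$ and large $j$. So every subsequence of $\vp_j(t)$ has a further subsequence converging smoothly to a Calabi flow $\vp(t)$ on $(0,t_0]$, with $|\vp(t)|\le Ct^{1/2}$. The Calabi energy decreases, so the limit has zero Calabi energy. It is therefore stationary, and hence zero. Thus $\vp_j(t_0)\to0$ in $C^\infty$, and the stability theorem of \cite{CH} applies.
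\end{pf}

For Theorem \ref{main1} we need the following results of Berman, Darvas and Lu, valid when $\omega$ is cscK. The functional $\M$ is nonnegative and invariant under $\mathrm{Aut}_0(M)$. It extends to a lower semicontinuous functional on finite energy potentials \cite{BDL1}, and each minimizer of the extension is a smooth cscK potential \cite[Theorem 1.4]{BDL2}. Moreover $\M(\omega')\ge c\inf_gJ(g^*\omega')-C$, where $J$ is Aubin's functional and $g$ ranges over $\mathrm{Aut}_0(M)$ \cite[Theorem 1.5]{BDL2}. The Chen-Tian formula for $\M$ gives $\Ent\le\M+CJ+C$. So every metric in $[\omega]$ can be moved by an automorphism so that
\begin{equation}\label{coercive}
\Ent\le C(\M+1).
\end{equation}

\begin{pf}[Proof of Theorem \ref{main1}]
Let $\omega_j=\omega+dd^c\vp_j$ be a sequence with $\sup\vp_j=0$ and $E_n(\omega_j)\to0$. Then $\Ca(\omega_j)\to0$ as well. After applying automorphisms we may assume \eqref{coercive}. Put $G_j=((R(\omega_j)-\mu)^2+j^{-2})^{1/2}$, and define $\ve_j\to0$ by $\int_MG_j^n\omega_j^n=\ve_j^nV$. By Yau's theorem, solve
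$$\omega_{\rho_j}^n=\ve_j^{-n}G_j^n\,\omega_j^n,\qquad\sup\rho_j=0.$$
The arithmetic-geometric mean inequality gives
\begin{equation}\label{dominate}
|R(\omega_j)-\mu|\le\ve_j\,\tr_{\omega_j}\omega_{\rho_j}.
\end{equation}
This is where the exponent $n$ is used. By (D) with $\vp'=0$,
$$\M(\omega_j)\le\frac{n\ve_j}V\int_M(-\vp_j)\,\omega_{\rho_j}\wedge\omega_j^{n-1}.$$
Integration by parts shows that the last integral equals
$$\int_M(-\vp_j)\,\omega\wedge\omega_j^{n-1}+\int_M(-\rho_j)(\omega_j-\omega)\wedge\omega_j^{n-1}\le\int_M(-\vp_j-\rho_j)\,\omega_j^n.$$
By Jensen's inequality and (B), the right side is at most $C(\Ent(\omega_j)+1)$. With \eqref{coercive} this gives $\M(\omega_j)\le C\ve_j(\M(\omega_j)+1)$. Hence $\M(\omega_j)\to0$ and the entropy is bounded. By \eqref{dominate} the sequence is tame, with $\psi_j=\ve_j\rho_j\to0$.

By Lemma \ref{global} a subsequence of $\vp_j$ converges uniformly. The limit minimizes $\M$, so it is the potential of a smooth cscK metric. Taking this as the reference metric, we can apply Proposition \ref{flow}.

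Arguing by contradiction, we obtain $\ve_1,t_1>0$ with the following property. If $E_n(\omega_0)<\ve_1$, then $\M(\omega_0)\le1$, the flow exists for all time and converges exponentially fast, and $|\Rm|\le t^{-1/2}$ on $(0,t_1]$. It remains to bound the curvature at later times. If $E_n(\omega_t)<\ve_1$, then $|R|\le C$ at time $t+t_1/2$, and so
$$E_n(\omega_{t+t_1/2})\le C\,\Ca(\omega_0)\le C\,E_n(\omega_0)^{2/n}.$$
If $\ve$ is small, the right side is less than $\ve_1$. We can then restart at every multiple of $t_1/2$, which gives $|\Rm|\le(t_1/2)^{-1/2}$ for $t\ge t_1/2$.
\end{pf}

\begin{pf}[Proof of Theorem \ref{main2}]
Changing $K$, we may assume that $\omega$ is Ricci-flat. Suppose that the theorem fails for a sequence $\omega_j$ with $\Ca(\omega_j)\to0$ and $\pm\Ric(\omega_j)\le K(\omega+\omega_j)$, the sign being fixed. Put $\psi_j=K\vp_j\pm F_j$. Then
$$2K\omega+dd^c\psi_j=K(\omega+\omega_j)\mp\Ric(\omega_j)\ge0,$$
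and taking the trace gives $|R(\omega_j)|\le nK+\tr_{\omega_j}(3K\omega+dd^c\psi_j)$. By Lemma \ref{cy}, $\psi_j\to0$ in measure, and hence in $L^1$ by compactness of $2K\omega$-psh functions. We have $F_j\le C-\psi_j-K\vp_j$, and $\vp_j\to0$ in $L^1$. So (B) bounds $e^{F_j}$ in $L^2$, and in particular bounds the entropy. The sequence is therefore tame, and $\vp_j\to0$ uniformly by (C). Proposition \ref{flow} gives a contradiction, since $\omega$ is the only cscK metric in its class.
\end{pf}

\section{Sharpness of the exponent}

Let $\Phi(s)$, $s=\log|z|^2$, be a radial K\"ahler potential on $\C^n$. Put $x=\Phi'(s)$ and $\Theta(x)=\Phi''(s)$. The Legendre transform $u(x)$ of $\Phi$ satisfies $u''=1/\Theta$. The volume form pushes forward to a multiple of $x^{n-1}dx$, and as in \cite{Ca},
\begin{equation}\label{radial}
R=\frac{n(n-1)}x-x^{1-n}\big(x^{n-1}\Theta\big)''.
\end{equation}
Fix $x_0\in M$ and coordinates centered there in which $\omega$ has potential $|z|^2+O(|z|^4)$. For small $r$, cutting off the error term gives a metric in $[\omega]$ that is Euclidean on $B_{2r}$, equals $\omega$ outside $B_{3r}$, and has curvature bounded independently of $r$. Suppose that a potential $\Psi$ on $\C^n$ equals $|z|^2$ outside $B_2$. To \emph{insert $\Psi$ at scale $r$} means to replace $|z|^2$ by $r^2\Psi(z/r)$ on $B_{2r}$. The resulting metric satisfies
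\begin{equation}\label{insert}
E_q\le Cr^{2n-2q}\Big(1+\int_{B_2}|R(dd^c\Psi)|^q(dd^c\Psi)^n\Big).
\end{equation}

\begin{pf}[Proof of Theorem \ref{main3}(a)]
Let $0\le\beta\le1$ be a smooth function supported in $(1,4)$ and equal to $1$ on $[2,3]$. For $m\ge1$ put $\Theta_m=x(1-\beta+\beta/m)$. Define $u_m$ by $u_m''=1/\Theta_m$ and $u_m=x\log x-x$ for $x\ge4$. The corresponding potential is smooth on $\C^n$ and equals $|z|^2$ outside $B_2$. Insert it at scale $r$ to obtain $\omega^{(m)}$. By \eqref{radial} and \eqref{insert}, $E_q(\omega^{(m)})\le Cr^{2n-2q}$ for $q=2,p$, uniformly in $m$.

We have $\de_m\Phi=-\de_mu$. The variation formula for $\M$ and two integrations by parts show that $\M(\omega^{(m)})-\M(\omega^{(1)})$ is a fixed positive multiple of
$$r^{2n}\int_0^4\Big[\big(n(n-1)-\mu r^2x\big)x^{n-2}(u_m-u_1)+x^{n-1}\log\frac{\Theta_m}{\Theta_1}\Big]dx.$$
Here $u_m\ge u_1$ everywhere, $u_m-u_1\ge c(m-1)$ on $[0,1]$, and $\Theta_m\ge\Theta_1/m$. So for each small $r$, $\M(\omega^{(m)})\to\infty$ as $m\to\infty$.

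Along the flow, $\M(\omega_t)\ge\M(\omega_0)-t\,\Ca(\omega_0)/V$. Take $\omega_0=\omega^{(m)}$ with $m$ so large that $\M(\omega_t)>1$ for $t\le T$. With $\ve_1$ as in the proof of Theorem \ref{main1}, we then have
$$\ve_1\le E_n(\omega_t)\le Cr^{2n-4}\sup_M|R(\omega_t)-\mu|^{n-2}.$$
Choosing $r$ small proves (a).
\end{pf}

For part (b) let $n=10$ and $D=y\,d/dy$. We use the shrinking profile theorem of \cite[Section 3]{OAI}. It provides $b>0$ and a smooth positive function $G$ on $[0,\infty)$, with $G(0)=1$ and $G'(0)<0$, such that
\begin{equation}\label{profile}
(D-1)(D+n-1)(D+n)(G-1)=\frac{y^2}2\Big(\frac1G-\frac1b\Big).
\end{equation}
Near $y=\infty$, $G$ is a smooth function of $y^{-2}$, with $G(\infty)=b$. In \cite{OAI} this profile is glued into $\mathbb{CP}^{10}$ with $U(10)$ symmetry, leaving the initial metric free. We keep the idea of leaving the initial metric free, but must glue into an arbitrary $M$ while controlling the energy.

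\begin{pf}[Proof of Theorem \ref{main3}(b)]
\emph{Step 1: the model.} Let $\Phi$ be the smooth radial potential with $y=\Phi'$ and $\Theta(y)=yG(y)$. By \eqref{radial} and \eqref{profile}, $dR/dy=\frac1{2b}-\frac1{2G}$. After adding a constant to $\Phi$, this integrates to $R=\frac1{2b}\Phi'-\frac12\Phi$. Hence
$$\phi(z,t)=|t|^{1/2}\,\Phi\big(s-\tfrac1{2b}\log|t|\big),\qquad t<0,$$
solves $\de_t\phi=R(dd^c\phi)$. Its scalar curvature at $z=0$ is $-110\,G'(0)|t|^{-1/2}$.

For large $y$, the profile $\Phi$ satisfies $bs=\log y+h_1(y^{-2})$ and $yR=h_2(y^{-2})$, with $h_1,h_2$ smooth up to $0$. So $x=\de_s\phi$ satisfies
$$bs=\log x+h_1(|t|/x^2),\qquad\phi=x/b-2|t|x^{-1}h_2(|t|/x^2).$$
By the implicit function theorem, $\phi$ is smooth on
$$\mathcal C=\big(\C^n\times(-\infty,0]\big)\setminus\{(0,0)\},$$
and $\phi(z,0)=a|z|^{2b}$ with $a>0$.

Let $\mathsf D(z,t)=(2^{1/b}z,16t)$. We say that $\psi$ has \emph{degree} $\xi\in\C$ if $\psi\circ\mathsf D=2^\xi\psi$. Thus $\phi$ has degree $2$. The quotient $Q=\mathcal C/\mathsf D$ is a compact manifold whose only boundary is at the final time $t=0$. Fix a smooth positive function $d$ of degree $1$. It is comparable to $|z|^b+|t|^{1/4}$. For a large multiple $k$ of $4$, define $H^k_\gamma$ by the norm
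$$\|\psi\|^2=\sum_{i+4l\le k}\int d^{\,2(i+4l-\gamma)-2n-4}\,|\nabla^i\de_t^l\psi|^2\,dV\,dt,$$
where $\nabla$ and $dV$ belong to the evolving metric.

\emph{Step 2: the linearized operator on the model.} Let $P=\de_t+\Delta^2+R^{p\bar q}\de_p\de_{\bar q}$ be the linearization of $\de_t-R$. We claim that $P:H^{k+4}_\gamma(\mathcal C)\to H^k_{\gamma-4}(\mathcal C)$ is an isomorphism for some $\gamma>2$.

For large $N$ put $\varrho^4=|t|+N^{-4}d^4$ and $w=\varrho^{2N}d^{-2n}$. With $C$ independent of $N$, we have $\varrho\le Cd$, $d\le N\varrho$, and
$$|\nabla w|\le C\varrho^{-1}w,\qquad|\nabla^2w|\le C\varrho^{-2}w,\qquad\de_t(w\,dV)\le\big(C-\tfrac N4\big)\varrho^{-4}w\,dV.$$
Let $\psi$ be real of degree $-N$. Then $w\psi P\psi\,dV\,dt$ descends to $Q$. We integrate by parts and discard the boundary term at $t=0$, which is nonnegative. This gives
\begin{align*}
\int_Qw\,\psi P\psi&\ge\int_Qw\Big(\tfrac12(\Delta\psi)^2-C\varrho^{-2}|\nabla\psi|^2+\big(\tfrac N8-C\big)\varrho^{-4}\psi^2\Big)\\
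&\ge\int_Qw\varrho^{-4}\psi^2,
\end{align*}
where the last step holds for large $N$ by interpolating the gradient term. So $P$ is injective on functions of degree $-N$. Applied to functions vanishing near $t=0$, the same inequality gives $\|\psi\|_{L^2}\le C_N\|P^*(w\psi)\|_{L^2}$ on a fundamental domain. By the Hahn-Banach theorem, $P\psi=f$ has a weak solution of degree $-N$ for every $f\in L^2_{loc}$ of degree $-N-4$. Interior parabolic estimates involve only the past, so they hold up to $t=0$. Hence the operator
$$P_\xi=d^{\,4-\xi}Pd^{\,\xi}:H^{k+4}(Q)\to H^k(Q)$$
between parabolic Sobolev spaces is invertible for $\xi=-N$.

The difference $P_\xi-P_{-N}$ is polynomial in $\xi$ and has order at most three, so it is compact. By the analytic Fredholm theorem, $P_\xi$ is invertible outside a discrete set. That set is invariant under $\xi\mapsto\xi+2\pi\sqrt{-1}/\log2$. So there is $\gamma\in(2,3)$ such that $P_\xi$ is invertible whenever $\mathrm{Re}\,\xi=\gamma$. Now take Fourier series for the action of $\mathsf D$, as in \cite[Section 3]{Ta}. This identifies $H^k_\gamma(\mathcal C)$ with the square integrable families of functions of degree $\xi$, where $\xi$ runs over one period of the line $\mathrm{Re}\,\xi=\gamma$. The claim follows from Plancherel's theorem.

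\emph{Step 3: an approximate flow on $M$.} Choose a radial function $\Psi$, smooth and strictly psh away from $0$, that equals $a|z|^{2b}$ plus a constant near $0$ and equals $|z|^2$ outside $B_2$. Insert it at scale $r$ to obtain $\omega_*$. On the cone, $|R|\le Cd^{-2}$ and the region $\{d\le s\}$ has volume $O(s^{2n})$. As $p<n$, \eqref{insert} shows that $E_p(\omega_*)$ is as small as we wish for small $r$. Fix such an $r$, and dilate the coordinates so that $\omega_*=dd^c\phi(\cdot,0)$ near $x_0$.

On $M\setminus\{x_0\}$ the equation $\de_t\bar\vp=R(\omega_*+dd^c\bar\vp)$ has a unique formal power series solution in $t$ with $\bar\vp(0)=0$. Near $x_0$ it is the Taylor series of $\phi(t)-\phi(0)$. By Borel's lemma, for some $t_2>0$ there is a smooth $\bar\vp$ on
$$W=\big(M\times[-t_2,0]\big)\setminus\{(x_0,0)\}$$
that has this Taylor series and equals $\phi(t)-\phi(0)$ near $x_0$. If $t_2$ is small, $\bar\omega_t=\omega_*+dd^c\bar\vp$ is a smooth K\"ahler metric in $[\omega]$ for each $t<0$. The error $e=\de_t\bar\vp-R(\bar\omega_t)$ is smooth, is zero near $x_0$, and vanishes to infinite order at $t=0$.

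\emph{Step 4: the correction.} Extend $d$ from a neighborhood of $(x_0,0)$ to a smooth positive function on $W$. Put $X=H^{k+4}_\gamma(W)$ and $Y=H^k_{\gamma-4}(W)$. Since $\gamma>2$ and $k$ is large, the Sobolev multiplication theorem on rescaled charts shows that
$$\mathcal N(\psi)=\de_t\psi-R(\bar\omega_t+dd^c\psi)+R(\bar\omega_t)$$
is a smooth map from a neighborhood of $0$ in $X$ to $Y$. We again denote its derivative at $0$ by $P$.

Near $(x_0,0)$, Step 2 gives a right inverse for $P$. Near any other point, a local right inverse is obtained by solving a Cauchy problem from a slightly earlier time. Patching these with cutoff functions gives a bounded $S:Y\to X$ such that $PS-I$ is compact, because the commutators have order at most three and compact support in $W$. So $P(X)$ is closed and has finite codimension.

Let $Y_0$ be the space of smooth functions with compact support in $\{t<0\}$. Smooth functions $f$ with compact support in $W$ are dense in $Y$. For such $f$, Borel's lemma gives a smooth $\psi$ with compact support in $W$ such that $f-P\psi$ vanishes to infinite order at $t=0$. Then $f-P\psi$ lies in the closure of $Y_0$. Thus $P(X)+Y_0$ is dense, and so $P(X)+Z=Y$ for some finite dimensional $Z\subset Y_0$.

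Let $\chi$ be a compactly supported cutoff function equal to $1$ near $0$. Then $\chi(t/\tau)e\to0$ in $Y$ as $\tau\to0$. By the implicit function theorem, for small $\tau$ we can solve
$$\mathcal N(\psi)+f=-\chi(t/\tau)\,e,\qquad\psi\in X,\quad f\in Z,$$
with $\|\psi\|_X$ as small as we wish. For $t<0$ close to $0$ we have $f=0$ and $\chi=1$, so $\omega_t=\bar\omega_t+dd^c\psi$ solves the Calabi flow. It is smooth by parabolic regularity.

The Sobolev embedding gives $|\nabla^i\psi|\le C\|\psi\|_Xd^{\,\gamma-i}$ for $i\le4$. Hence $\omega_t^n\le2\bar\omega_t^n$ and
$$|R(\omega_t)-R(\bar\omega_t)|\le C\|\psi\|_X\,d^{\,\gamma-4}.$$
As $\gamma>2$, it follows that $R(\omega_t)(x_0)\to\infty$ as $t\to0$. For each $q<n$, the integral $\int_Md^{-2q}\bar\omega_t^n$ is bounded independently of $t$. Therefore $E_p(\bar\omega_t)\to E_p(\omega_*)$, and
$$\limsup_{t\to0}E_p(\omega_t)\le2^pE_p(\omega_*)+C\|\psi\|_X^p.$$
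The right side is less than $\ve$ if we choose first $r$ and then $\tau$ small. A time slice $\omega_t$ with $t<0$ close to $0$ is the required initial metric.
\end{pf}

\end{document}
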